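\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\def\R{\mathbb{R}}
\newcommand{\la}{\lessapprox}
\newcommand{\tO}{\tilde O}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{The flat Vlasov-Poisson system---finite time blow-up of smooth solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Vlasov-Poisson system for particles which move in a plane and
interact through the three dimensional Newtonian potential. We show that
smooth, compactly supported solutions can break down in finite time, for
attractive and for repulsive forces. The support and the force stay bounded
while the gradient of the spatial density does not. Data which blow up in
arbitrarily short time are dense with respect to every H\"older norm of
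exponent less than one.
\end{abstract}

\section{Introduction}
A disk galaxy is much thinner than it is wide, and a common idealization puts
all its stars into one plane \cite{BT}. Their phase space density
$f=f(t,x,v)\ge0$, with $x,v\in\R^2$, then obeys the flat Vlasov-Poisson system
\begin{equation}\label{vlasov}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,
\end{equation}
\begin{equation}\label{field}
E=E[f]=-\gamma\ \mathrm{p.v.}\!\int\frac{x-y}{|x-y|^3}\,\rho_f(t,y)\,dy,\qquad
\rho_f=\int f\,dv .
\end{equation}
Here $\gamma=1$ for gravity, while $\gamma=-1$ describes a sheet of charges.
The field is a Riesz transform of $\rho_f$, so it has one derivative less than
a field given by the Poisson equation.

For the usual Vlasov-Poisson system classical solutions are global in two
\cite{UO} and three \cite{LP,Pf} dimensions. Recent large data results in
higher dimensions \cite{Ka} also concern forces which are no more singular than
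the Coulomb force. For (\ref{vlasov}), (\ref{field}), Dietz \cite{Di} obtained
local classical and global weak solutions. Stable steady states were found in
\cite{Re,FR}, with estimates which hold as long as the perturbed solution
exists. Whether smooth solutions are global has remained open. Choi and Jeong
\cite[Section 1.1]{CJ} record that in the plane this is unknown for every
interaction more singular than the Coulomb one. The known blow-up proofs
\cite{Ho,BDIV,CJ} use the virial identity. They need an attractive potential at
least as singular as $|x|^{-2}$ and do not apply here.

We answer the question for the flat system in the negative. The mechanism rests
on a simple observation. A function $\epsilon\,n((x\wedge v)/\beta)\,\chi(v)$ is
stationary under free streaming, and its field has a gradient of order
$\epsilon/\beta$ at the origin. Thus a weak beam exerts a strong and lasting
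tidal force if it is concentrated near the orbits which hit one point. We use
such a force to squeeze a second, much weaker and initially very smooth cloud
onto an unstable manifold. We then bend this manifold until it agrees to high
order with the set of orbits which hit a new, moving point, and we repeat.

The scheme of layers, each of which amplifies the next, comes from the work of
C\'ordoba, Mart\'\i nez-Zoroa, and Zheng on incompressible fluids
\cite{CMZ,CM}. It has recently given blow-up from smooth data without forcing
\cite{OAI,Z,Dai,ABC}. Fixing a layer at a later time and following it back to
time zero is also part of that scheme, cf.\ \cite{Dai}. Our use of short
crossing times is in the spirit of \cite{Pf}. Steering kinetic flows by
auxiliary particles or by potentials is a theme of control theory
\cite{GH,KPS}. No result of these papers is needed below. Two difficulties are
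specific to our problem. The new beam has to be aimed far more accurately than
we know the field which aims it; this is achieved by Brouwer's theorem. And
almost all of the cloud leaves the hyperbolic point too early to be of use; we
park this part near degenerate equilibria, where it does no harm.

Section~\ref{secmain} contains the main result and Section~\ref{secprel} two
general estimates. In Section~\ref{secmodel} we describe the force which each
beam has to produce and state the induction step. Sections~\ref{secflow} and
\ref{secpert} treat the flow before and after a new beam is added. The
induction step is completed in Section~\ref{secstep} and the theorem in
Section~\ref{secproof}. Some elementary facts on the model force are proved in
an appendix.

\section{Setup and main result}\label{secmain}
By a solution we mean a non-negative $C^\infty$ solution of (\ref{vlasov}),
(\ref{field}) whose support is compact on compact time intervals. We use the
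standard local theory, which follows from the $H^s$ energy estimate, cf.\
\cite[Theorem 1.1]{CJ}. Non-negative data in $C_c^\infty(\R^4)$ launch a unique
solution, forward and backward in time. It depends continuously on the data in
every $H^s$, and it can be continued as long as its support and its $H^6$ norm
stay bounded.

\begin{thm}\label{main}
Let $\gamma=\pm1$, $0\le f_\ast\in C_c^\infty(\R^4)$, $0<\vartheta<1$, and
$\delta>0$. Then there exists $0\le f_0\in C_c^\infty(\R^4)$ with
$\|f_0-f_\ast\|_{C^{0,\vartheta}}<\delta$ such that the solution with data $f_0$
has a maximal interval of existence $[0,t^\ast[$ with $t^\ast<\delta$. On this
interval the support of $f$ and the field $E$ are uniformly bounded, and
\[
\limsup_{t\to t^\ast}\|\nabla_x\rho_f(t)\|_\infty
=\limsup_{t\to t^\ast}\|\nabla_xE(t)\|_\infty=\infty .
\]
\end{thm}

\noindent{\bf Remark.}
An $L^2$ estimate gives uniqueness among compactly supported $C^1$ solutions, so
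no such solution with data $f_0$ reaches $t^\ast$. Every continuous, compactly
supported state, stable or not, is a uniform limit of data which blow up. We do
not claim that blow-up is generic or that it occurs in axial symmetry.

\section{Preliminaries}\label{secprel}
All our functions on phase space are supported in $|v|\le2$, and $\nabla$ stands
for all derivatives in $x$ and $v$. For $2\le p<\infty$ the boundedness of the
Riesz transforms gives
\begin{equation}\label{riesz}
\|\nabla^jE[u]\|_p\le C\|\nabla^ju\|_p .
\end{equation}
A time interval $I$, a curve $x^\ast:I\to\R^2$, and a number $0<\kappa<1/2$
define a \emph{strip}
\[
S=\{(t,x)\mid t\in I,\ |x_1-x_1^\ast(t)|\le\kappa\}.
\]
We call a set of points $(t,x,v)$ \emph{thin} with respect to $S$ if its
$v$-section at $(t,x)$ has measure at most $\kappa$, except possibly when
$t\in I$ and $|x_1-x_1^\ast(t)|\le\kappa^2$.

\begin{lem}\label{thinfield}
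If $u$ is supported in a thin set, then at each time
\[
\|\mathbf 1_{S^c}\nabla^jE[u]\|_p\le C\kappa^{1/2}\|\nabla^ju\|_p .
\]
\end{lem}
\begin{proof}
It suffices to consider $j=0$ and $x^\ast=0$. Write $\rho_u=\rho_1+\rho_2$, where
$\rho_2$ is the part in $|x_1|\le\kappa^2$; for $t\notin I$ let $\rho_2=0$. By
H\"older's inequality $\|\rho_1\|_p\le\kappa^{1-1/p}\|u\|_p$. Since
$\int|x-y|^{-2}dy_2=\pi/|x_1-y_1|$, Young's inequality shows that for
$|x_1|>\kappa$ the field of $\rho_2$ has $L^p(dx_2)$ norm at most
$C\kappa^{2-2/p}|x_1|^{-1}\|u\|_p$. Integration in $x_1$ gives the bound
$C\kappa^{1-1/p}\|u\|_p$, and $1-1/p\ge1/2$.
\end{proof}

Inside the strip we use that particles cross it quickly.

\begin{lem}\label{crossing}
Let $u\ge0$ satisfy $\frac{d}{dt}u\le h_0+h_1$ along a measure preserving flow on
a time interval $J$ which starts at $t_0$. Suppose that each orbit spends time
at most $\delta$ in $\{h_1\neq0\}$. Then for $p\ge2$,
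\[
\sup_J\|u\|_p\le\|u(t_0)\|_p+|J|\sup_J\|h_0\|_p
+(\delta|J|)^{1/2}\sup_J\|h_1\|_p .
\]
\end{lem}
\begin{proof}
We may assume $\delta\le|J|$. Integrate along orbits and use
$(\int|h_1|\,dt)^p\le\delta^{p-1}\int|h_1|^p\,dt$.
\end{proof}

\section{The model field and the induction step}\label{secmodel}
The model is formulated in variables of its own: time $\tau$, position $(X,Y)$,
and velocity $(V,W)$. Fix an integer $m\ge6$ and a large number $T$, and let
\[
M=1000m+1,\quad N=6M,\quad \tau_1=T+1,\quad\tau_2=T+2 .
\]
Choose odd functions $h,k\in C_c^\infty(]-2,2[)$ with $Yh(Y)\ge0$ and
\[
h(Y)=Y(1-Y^2)^2,\quad k(Y)=-Y+Y^M\quad\mbox{for }|Y|\le3/2 .
\]
Let $U(\tau,Y)$, $\tau\le\tau_1$, be smooth, odd in $Y$, supported in $|Y|<2$, and
zero at $Y=\pm1$. We require that $U=0$ for $\tau\le1$, that $U=h$ for
$2\le\tau\le T$, and that near $\tau=\tau_1$ it solves $U_\tau+UU_Y=0$ with
$U(\tau_1)=k$. The two transitions are chosen independently of $T$, up to a time
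shift. Let $\Phi=U_\tau+UU_Y$, extended by zero for $\tau\ge\tau_1$. The model
equations are
\begin{equation}\label{model}
\ddot X=0,\qquad\ddot Y=\Phi(\tau,Y)+\phi^a(\tau,Y-X),\qquad
\phi^a(\tau,y)=\sum_j a_j\,\phi_j(\tau-T,y),
\end{equation}
with finitely many functions $\phi_j\in C_c^\infty(]-1,0[\times\R)$ and a control
parameter $a$, $|a|\le1$.

Consider the hypersurface formed by the orbits with $W(0)=0$. For $a=0$ it is the
graph $W=U$ up to time $\tau_1$. Afterwards the orbit with $Y(\tau_1)=y$ moves
freely, and for $|y|\le3/2$ it has $Y=y^M$ and $W=k(y)$ at time $\tau_2$. Hence
for small $a$ and $y$ the hypersurface at time $\tau_2$ is a graph
$Y=B^a(X,V,W)$, where
\[
B^0=B^0(W)=-W^M+O(|W|^{2M-1}).
\]
For odd $\mu\ge3$ and $n\in C_c^\infty(\R)$ let
\[
\mathcal K_\mu n(y)=-2\gamma\ \mathrm{p.v.}\!\int\frac{1}{y-z}
\int n(z+\theta^\mu)\,d\theta\,dz .
\]
The following facts are proved in the appendix.

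\begin{lem}\label{facts}
\begin{itemize}
\item[(a)] If $|\dot Y-U(\tau,Y)|\le T^{-3}$, then $\int_JU_Y\,d\tau\ge-C\log T$
along this curve for each interval $J\subset[0,\tau_1]$.
\item[(b)] $|h_Y|\le1$ on $[-1,1]$, and $-3\le(hh_Y)_Y\le1$ on a neighborhood of
$[-1,1]$.
\item[(c)] The $\phi_j$ can be chosen, independently of $T$, such that the map
which sends $a$ to the $N$-jets of $B^a$ at $(0,0,0)$ and $(0,1,0)$ has an
invertible derivative at $a=0$.
\item[(d)] For $R\ge T^2$ there are smooth functions $n_0,n_1\ge0$ of $(\tau,y)$,
supported in $[1/2,T+2]\times[-R,R]$, such that
$\mathcal K_\mu n_0-\Phi$, $\mathcal K_\mu n_1-\phi^a$, and their derivatives are
$O(TR^{-1/2})$ for $|y|\le5T$. The $n_i$ and their derivatives are bounded
independently of $T$, $R$, and $a$, and they are affine in $a$.
\end{itemize}
\end{lem}

We now describe solutions whose field imitates the model. Given a time
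$t_0\ge0$, scales $\lambda,\ell_1,\ell_2>0$, and a smooth curve $x^\ast$ on the
\emph{window} $I=[t_0,t_0+(T+3)/\lambda]$, we introduce scaled variables by
\begin{equation}\label{scaled}
t=t_0+\tau/\lambda,\qquad x=x^\ast(t)+(\ell_1X,\ell_2Y).
\end{equation}
A field $E$ then becomes the force $F_j=(E_j-\ddot x_j^\ast)/(\lambda^2\ell_j)$.
Let
\[
\omega=\ell_2/\ell_1,\qquad\Gamma=(T\lambda\ell_1)^{-1},\qquad
\eta=\exp(-(\log T)^{5/4}).
\]
Note that $T^C\eta\to0$ for every $C$. A \emph{stage} of order $m$ and length $T$
consists of such data, a number $\kappa$ with the strip $S$ defined by
$I,x^\ast,\kappa$, and a family of solutions $f=f^a$, $|a|\le1$, on
$[0,\sup I]\subset[0,1]$. The family is continuous in $a$ with values in
$C^\infty$, and the following holds.
\begin{itemize}
\item[(S1)] $T^3\le\lambda\le e^{\sqrt T}$, $\ell_2\ge e^{-\sqrt T}$,
$\omega\le1/\log T$, $\Gamma\ge T^2$, and $\kappa\le T^{-4}$.
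\item[(S2)] For $t\in I$, $|X|\le4T$, $|Y|\le4$, the derivatives of order
$0,\dots,N+2$ with respect to $(\Gamma\tau,X,Y)$ of
\[
F-\bigl(-\omega^2\phi^a(\tau,Y-X),\ \Phi(\tau,Y)+\phi^a(\tau,Y-X)\bigr)
\]
are bounded by $\eta$.
\item[(S3)] $|E|$, $|x^\ast|$, $|\dot x^\ast|$, and $|\ddot x^\ast|$ are at most
$1-T^{-1/2}$. On $\supp f(t_0)$ the same bound holds for $|x|$ and $|v|$, and
$v_1\ge\dot x_1^\ast(t_0)+T^{-1/2}$.
\item[(S4)] $|\nabla E(t,x)|+\|\nabla f(t,x,\cdot)\|_2\le\sqrt T$ for
$(t,x)\notin S$.
\item[(S5)] On $I$ we have $f=f_1+f_2$, where $f_1,f_2$ have disjoint supports and
solve (\ref{vlasov}) with the field $E$. Moreover $|\nabla f_1|\le\sqrt T$ and
$|\nabla f_2|+|\nabla E|\le\kappa^{-1/4}$, and the $e^{-\sqrt T}$-neighborhood of
$\supp f_2$ in $(x,v)$ is thin with respect to $S$.
\end{itemize}
For a stage let $L_j=\log(2+\sup_{a,t}\|f^a(t)\|_{H^j})$. From now on primes mark
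the objects of the next stage.

\begin{prop}\label{step}
Let $6\le m\le m'$ and $s\ge10^7m'$. There is $T_0$ with the following property.
Each stage of order $m$ and length $T\ge T_0$ with $L_{s+5}\le\sqrt T$ has a
member $\bar f$ for which there is a stage of order $m'$ and length
$T'=\exp(T^{2/3})$, with $t_0'=t_0+\tau_2/\lambda$ and $I'\subset I$, whose members
$f$ satisfy:
\begin{itemize}
\item[(a)] $\|f(t)-\bar f(t)\|_{H^m}\le e^{-T/4}$ for $0\le t\le t_0$;
\item[(b)] $|\nabla E[f-\bar f]|+|\nabla\rho_{f-\bar f}|\le1$ for $t_0\le t\le t_0'$;
\item[(c)] $L_j'\le C_j(L_j+e^{2\sqrt T})$ for all $j$, where $C_j$ depends only on
$j,m,m',s$.
\end{itemize}
\end{prop}

\section{Properties of the unperturbed flow}\label{secflow}
In this and the next two sections we assume the hypotheses of
Proposition~\ref{step}. Constants depend only on $m,m',s$, the number $T$ is
large, and $o(1)$ refers to $T\to\infty$. We write
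\[
A\la B\quad\mbox{or}\quad A=\tO(B)\qquad\mbox{if}\qquad|A|\le\exp(CT^{9/10})\,B .
\]
By (S1), passing between physical and scaled variables costs only such a factor.
All derivatives of $f^a$ and $E[f^a]$ in $(t,x,v)$ up to order $s+1$ are $\la1$,
and so is $T'$. We fix
\begin{gather*}
\nu=e^{-T/(4M)},\quad r=\nu^{200},\quad\beta=re^{-T}=\nu^{4M+200},\quad
\alpha=\beta^{1/M}\in[\nu^5,\nu^4],\\
\epsilon=\beta\nu^{-2}\alpha^{-2}\le\beta\nu^{-12},\quad
\kappa'=\nu^{100},\quad\lambda'=\lambda/\nu .
\end{gather*}
The new beam will have amplitude about $\epsilon$, and its thickness will shrink
from $r$ to $\beta$. Every positive power of $\nu$ beats the factor hidden in
$\la$. The new window $I'$ is given by $\tau_2\le\tau\le\tau_2+(T'+3)\nu$.

We cut off the error term in (S2) outside the region $|X|\le3T$, $|Y|\le3$, which
the orbits used below never leave. The orbits of $F$ with $W(0)=0$ form a
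hypersurface $\Sigma$. It is a graph $W=H(\tau,X,V,Y)$ as long as there is a
solution of
\[
DH=F_2,\quad H(0)=0,\qquad\mbox{where }
D=\partial_\tau+V\partial_X+F_1\partial_V+H\partial_Y .
\]
We define $P=(P_1,P_2)$ and $\Lambda$ by
\[
DP=0,\quad P(0)=(X+\tau_2V,V),\qquad D\Lambda=H_Y,\quad\Lambda(0)=0 .
\]
We will choose small constants $c$, $a_0$, and $\varsigma$, in this order.

\begin{lem}\label{graph}
For $|a|\le a_0$ the function $H$ exists up to time $\tau_1$.
\begin{itemize}
\item[(a)] In $C^{N+2}$, $H$ differs from $U$ by at most $T^C\eta$ for
$\tau\le T-1$, and from its counterpart for the model (\ref{model}) by $o(1)$
afterwards.
\item[(b)] $P-(X+(\tau_2-\tau)V,V)=o(1)$ in $C^2$, and $|\nabla\Lambda|\le T^C$.
\item[(c)] Along a curve $(X,V,Y)(\tau)$ with $|\dot Y-H|\le\nu$ we have
$\int_JH_Y\,d\tau\ge-C\log T$ for each interval $J$. If $|Y(0)|\le1$, then
$|Y|\le1+o(1)$ up to time $T-1$, and $|Y(\tau_1)|\le1+1/(3M)$. If
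$|Y(\tau_1)|\le2c$, then $|Y|\le1/2$ at all earlier times and
$\int_0^{\tau_1}H_Y\,d\tau=T+O(1)$.
\end{itemize}
\end{lem}
\begin{proof}
For $\tau\le T-1$ the difference $d=H-U$ solves $Dd+U_Yd=F_2-\Phi$, where
$F_2-\Phi$ and $F_1$ are $O(\eta)$ in $C^{N+2}$. For
$u=\partial_X^i\partial_V^j\partial_Y^ld$ we find that $Du+(l+1)U_Yu$ is a sum of
three kinds of terms: $-j\,\partial_X^{i+1}\partial_V^{j-1}\partial_Y^ld$, bounded
multiples of derivatives of $d$ of lower total order, and terms
$O(\eta+\|d\|^2)$, where $\|d\|$ is the $C^{N+2}$ norm. As long as
$\|d\|\le T^{-3}$, Lemma~\ref{facts}\,(a) bounds the integrating factor by $T^C$.
Induction on the total order and on $j$ gives $\|d\|\le T^C(\eta+\|d\|^2)$, and
hence $\|d\|\le T^C\eta$. The same argument applies to the derivatives of
$\Lambda$ and to the difference in (b), whose source is $O(T\eta)$. The remaining
time interval has length two, and on it $F$ differs from the model by
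$O(\eta+\omega^2)=o(1)$. Continuous dependence yields (a) and (b).

The first claim in (c) follows from (a) and Lemma~\ref{facts}\,(a). For
$2\le\tau\le T-1$ we have $\dot Y=h(Y)+O(T^C\eta)$. Since $h=O(T^{-3})$ within
distance $T^{-3/2}$ of $\pm1$, the curve cannot pass these zones outward in time
$T$. If $|Y(T-1)|\le1/4$, then backward in time
$|Y|\le Ce^{\tau-T}+T^C\eta$, and $h_Y=1+O(Y^2)$. On the two remaining bounded
time intervals $\dot Y=U+O(a_0)+o(1)$, and $U$ vanishes at $0$ and $\pm1$.
\end{proof}

The \emph{target} is the orbit $(X^\ast,Y^\ast)$ of $F$ which at time $\tau_2$ has
position $0$ and velocity $(-\Gamma,0)$. In physical variables we call it
$x^{\ast\prime}$; at that time its velocity is $\dot x^\ast-(1/T,0)$. It defines
the new strip $S'$, together with $I'$ and $\kappa'$. An orbit with
$|X|,|Y|,|V|,|W|\le2$ at time $\tau_2$ meets the line $X=X^\ast$ at a unique nearby
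time $\tau_c=\tau_2-\sigma/\Gamma$. At that time we let
\[
\tilde V=V-\dot X^\ast-\Gamma,\qquad\tilde W=W-\dot Y^\ast,\qquad b=Y-Y^\ast .
\]
Thus $b$ is the impact parameter. If we use $\Gamma\tau$ as time, then (S2) shows
that the map $(X,V,W,Y)(\tau_2)\mapsto(\sigma,\tilde V,\tilde W,b)$ differs from
the identity by $o(1)$ in $C^{N+2}$.

We also label an orbit by the values of $P$, $\Lambda$, $y=Y$, and $\xi=W-H$ at
time $\tau_1$. For $|y|\le2c$ the hypersurface $\Sigma=\{\xi=0\}$ is a graph
$b=B(\sigma,\tilde V,\tilde W)$, and $B=B^a+o(1)$ in $C^{N+1}$. The next lemma aims
the beam.

\begin{lem}\label{aim}
There is $a$ with $|a|\le a_0$ such that for $i=0,1$ the $N$-jet of
$B-B^0(\tilde W-i\varsigma)$ vanishes at $(0,i,i\varsigma)$.
\end{lem}
\begin{proof}
The pair of jets is a continuous function $\mathcal J(a)$, and
\[
\mathcal J(a)=\mathcal Aa+O(|a|^2+\varsigma)+o(1),
\]
where $\mathcal A$ is the invertible derivative from Lemma~\ref{facts}\,(c). If
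$a_0$ is small, $\varsigma$ is small compared with $a_0$, and $T$ is large, then
$a\mapsto a-\mathcal A^{-1}\mathcal J(a)$ maps the ball $|a|\le a_0$ into itself.
By Brouwer's theorem it has a fixed point.
\end{proof}

We fix this $a$ and let $\bar f=f^a$, $\bar E=E[\bar f]$. Let $z_i$ be the orbit in
$\Sigma$ with $(\sigma,\tilde V,\tilde W)=(0,i,i\varsigma)$ and let
$P^i=(0,i)+o(1)$ be its label. Near $z_i$ we write $\theta=\tilde W-i\varsigma$.
Then $(P,\theta)$ are coordinates on $\Sigma$, and they differ from
$(\sigma,\tilde V,\theta)$ by $o(1)$ in $C^2$. Let $c_i$ be the value of
$\partial\tau_c/\partial P_1$ at $z_i$ in these coordinates, so that
$\Gamma c_i=-1+o(1)$ and
\begin{equation}\label{tauc}
\tau_c-\tau_2=c_i(P_1-P_1^i)
+O\bigl(|\theta|+|P_2-P_2^i|+|P_1-P_1^i|^2\bigr).
\end{equation}
If $|P-P^i|\le2\nu^{9/10}$ and $|y|\le2c$, then
$|\sigma|+|\tilde V-i|\le C(|\theta|+\nu^{9/10})$. By Lemma~\ref{aim} and Taylor's
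formula,
\begin{equation}\label{taylor}
|\partial_{\tilde W}^j(B+\theta^M)|\le C|\theta|^{2M-1-j}+\beta\nu^2,\qquad j=0,1,2 .
\end{equation}
For small $c$ it follows that
\begin{equation}\label{lower}
|B|\ge\tfrac12|\theta|^M-\beta,\qquad
|B_{\tilde W\tilde W}|-|B_{\tilde W}|\ge|\theta|^{M-2}-\beta .
\end{equation}

We define a set $\mathcal T$ which will contain the new beam. For
$\tau\le\tau_1$ it is given by $|V|\le2$, $|W-H|\le r/\nu$. For $\tau>\tau_1$, up
to the end of $I'$, it consists of the orbits which for some $i$ satisfy
\begin{gather*}
|P_1-P_1^i|\le\nu^{9/10},\quad c_i(P_1-P_1^i)\ge\nu/3,\quad|P_2-P_2^i|\le\nu^3,\\
|y|\le1+1/(2M),\quad|\xi|\le r/\nu,\quad\mbox{and}\quad
|\xi|\le\beta/\nu\ \mbox{ if }|y|\le c .
\end{gather*}

\begin{lem}\label{thin}
The set $\mathcal T$ is thin with respect to $S'$.
\end{lem}
\begin{proof}
For $\tau\le\tau_1$ the sections have measure $\la r/\nu$, which suffices. Let
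$\tau>\tau_1$. In the model with $a=0$ we have $Y=y+(\tau-\tau_1)k(y)$, and
$\partial Y/\partial y$ is bounded below by a positive constant for $|y|\ge c/2$.
For small $a_0$ the corresponding two pieces of $\Sigma$ are therefore graphs over
$(X,V,Y)$ with bounded slope. They again contribute $\la r/\nu$.

For $|y|\le2c$ the hypersurface is a graph $Y=G(\tau,X,V,W)$ with bounded
derivatives, and $G_\tau+VG_X+F_1G_V+F_2G_W=W$. Now $F=O(\eta)$ in $C^2$, so along
orbits in $\Sigma$,
\[
\tfrac{d}{d\tau}G_W=1+o(1),\qquad\tfrac{d}{d\tau}G_{WW}=o(1).
\]
At time $\tau_c$ these two derivatives of $G$ equal those of $B$. By (\ref{lower}),
\[
|G_W|+|G_{WW}|\ge\tfrac12|\tau-\tau_c|+|\theta|^{M-2}-\beta .
\]
If $\tau\le\tau_2$, then (\ref{tauc}) shows that $\tau_c-\tau\ge\nu/4$ or
$|\theta|\ge\nu/C$. If $t\in I'$ and $|x_1-x_1^{\ast\prime}|>\kappa'^2$, then
$\nu^{200}\la|\tau-\tau_c|$. So at all points of $\mathcal T$ with $|y|\le c$
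which we have to consider,
\[
|G-Y|\le C\beta/\nu,\qquad|G_W|+|G_{WW}|\ge\nu^M .
\]
Fix $(\tau,X,Y,V)$ and divide the range of $W$ into $C\nu^{-M}$ equal intervals. On
each interval which contains such a point, $|G_W|$ or $|G_{WW}|$ is at least
$\nu^M/4$ throughout. The admissible $W$ thus have measure at most
$C\nu^{-M}(\beta\nu^{-1-M})^{1/2}\le C\nu^{M/2}$.
\end{proof}

\section{Properties of the perturbed solution}\label{secpert}
\setlength{\emergencystretch}{2em}
Let $n_0,n_1$ be given by Lemma~\ref{facts}\,(d) for the model of order $m'$ and
length $T'$, with control parameter $a'$, $\mu=M$, and $R=\exp(T^{9/10})$. Let
$0\le\chi\in C_c^\infty(]-1,1[)$ be even with $\chi=1$ on $[-1/2,1/2]$. At time
$\tau=0$ we define
\begin{equation}\label{data}
g_0=\epsilon\sum_{i=0,1}\epsilon_i\,\chi(Y)\,
\chi\Bigl(\frac{P_2-P_2^i}{\alpha}\Bigr)\,
n_i\Bigl(\frac{c_i(P_1-P_1^i)}{\nu},\frac{d_iW}{r}\Bigr).
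\end{equation}
Here $d_i$ is the value of $e^{T-\Lambda}\,\partial(b-B)/\partial\xi$ at $z_i$. By
Lemma~\ref{graph}, $|d_i|$ is bounded above and below by positive constants. The
numbers $\epsilon_i>0$, with $\epsilon_i^{\pm1}\la1$, will be fixed in
Section~\ref{secstep}. We have
\begin{equation}\label{datasmall}
|\nabla^jg_0|\la\epsilon r^{-j},\qquad\|g_0\|_1\la\epsilon r,\qquad
\|g_0\|_{H^m}\le e^{-T/2}.
\end{equation}
The members of the new stage are the solutions $f$ with
\[
f(t_0)=\bar f(t_0)+g_0 .
\]
They depend continuously on $a'$. For $t\ge t_0$ we write $f=\bar f+w_1+w_2+g$,
where $\bar f_j+w_j$ and $g$ are transported by $E=E[f]$ and start from
$\bar f_j(t_0)$ and $g_0$. Let $e=E-\bar E$.

\begin{lem}\label{shadow}
Consider an orbit of $E$ on $[t_0,t]$, $t\le\sup I'$, along which
$\int|e|\,dt\la\beta\nu^{36}$.
\begin{itemize}
\item[(a)] If it starts in $\supp g_0$, then it stays in $\mathcal T$, together with
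its $e^{-\sqrt{T'}}$-neighborhood.
\item[(b)] Let $t$ correspond to $\tau\ge\tau_1$, and let $P,\Lambda,y,\xi$ be the
labels of the orbit of $\bar E$ with the same endpoint. Suppose that the orbit
starts in $\supp g_0$, or that $|P-P^i|\la\nu$, $|y|\le c$, and $|\xi|\la\beta$.
Then its initial values satisfy
\[
P(0)=P+\tO(r),\qquad
\xi=e^{-\Lambda}(1+\tO(r))\,W(0)+\tO(\beta\nu^{36}),
\]
and $|Y(0)|\le1/2$ if $|y|\le c$.
\end{itemize}
\end{lem}
\begin{proof}
After time $\tau_1$ the two orbits differ by $\tO(\beta\nu^{36})$. Before that
time let $\hat e$ be the scaled version of $e$, and evaluate $\xi=W-H$, $P$, and
$\Lambda$ along the orbit of $E$. Then $\dot Y=H+\xi$ and
\begin{gather*}
\dot\xi=-H_Y\xi+\hat e_2-H_V\hat e_1,\qquad\dot P=P_Y\xi+P_V\hat e_1,\\
\dot\Lambda=H_Y+\Lambda_Y\xi+\Lambda_V\hat e_1 .
\end{gather*}
We claim that $|\xi|\la r$ throughout. For an orbit which starts in $\supp g_0$
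this follows from the first claim of Lemma~\ref{graph}\,(c) and a continuity
argument. In the other case we argue backward from $\tau_1$. As long as
$|\xi|\le\nu$ we have $|Y|\le1/2$, so that $|H_Y|\le1+1/T$ outside a set of times of
bounded length. Hence $|\xi|\la e^T\beta=r$. In both cases $P$ changes by
$\tO(r)$, which keeps the orbit in $|V|\le2$, $|X|\le3T$. Moreover
$\Lambda=\int_0^\tau H_Y+\tO(r)$, and integration of the equation for $\xi$ gives
(b). Part (a) follows from this, (\ref{data}), and Lemma~\ref{graph}\,(c), since
$e^{-\sqrt{T'}}$ is smaller than every power of $\nu$.
\end{proof}

\begin{lem}\label{window}
The solution $f$ exists on $[t_0,\sup I']$, and Lemma~\ref{shadow}\,(a) applies to
all orbits in $\supp g$. With $w=w_1+w_2$ and $0\le j<s$,
\begin{align*}
|\nabla^jg|+|\nabla^je|&\la\beta^{1-j}\nu^{-13},\\
|\nabla^jw|+|\nabla^jE[w]|+\mathbf 1_{(S')^c}|\nabla^je|&\la\beta^{1-j}\nu^{37}.
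\end{align*}
The first bound holds for derivatives of $e$ in $(t,x)$ as well.
\end{lem}
\begin{proof}
Let $p=20M$, $\beta_\tau=re^{-\tau}$, and
\[
[u]=\sum_{j\le s}\beta_\tau^j\|\nabla^ju\|_p .
\]
For $g$ we compute this norm in scaled variables, and for $w_j$ in physical ones.
Since $\beta^{-4/p}\le\nu^{-1}$, Sobolev's inequality gives
\begin{equation}\label{sob}
\beta_\tau^j\|\nabla^ju\|_\infty\la\nu^{-1}[u],\qquad j<s,
\end{equation}
and the same holds for functions on a half plane. Let $\mathcal G$ and
$\mathcal W_j$ be the suprema of $[g]$ and $[w_j]$ over an interval $[t_0,t]$, and let
$\mathcal W=\mathcal W_1+\mathcal W_2$. We assume that on this interval
\[
\mathcal G\le\epsilon/\nu,\qquad\mathcal W\le\epsilon\nu^{49},\qquad
\supp g\subset\mathcal T,
\]
and that $w_2$ is supported in the thin set of (S5). We improve each of these
assumptions.

\smallskip\noindent{\em The supports.}
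By (\ref{riesz}), (\ref{sob}), and Lemmas~\ref{thinfield} and \ref{thin}, we have
$|e|\la\beta\nu^{-14}$ everywhere and $|e|\la\beta\nu^{36}$ outside $S'$. So
$|E|\le1$, and on $I$ velocities change by at most $2T^{-2}$. By (S3), orbits which
meet the support of $\bar f$ or $w_j$ spend time at most $C\kappa\sqrt T$ in $S$.
These orbits, and those with scaled velocity $|V|\le2$ on $I'$, spend time at most
$C\kappa'T$ in $S'$. Along all of them
\begin{equation}\label{inte}
\int|e|\,dt\la\beta\nu^{36}.
\end{equation}
Lemma~\ref{shadow} improves the assumption on $\supp g$. By (S4) and (S5),
$\int|\nabla\bar E|\,dt\le1$ along every path which spends time at most
$C\kappa\sqrt T$ in $S$. Gronwall's lemma shows that the particles of $\bar f_2$ are
displaced by $\tO(\beta)$ only. This improves the assumption on $\supp w_2$.

\smallskip\noindent{\em The norm of $g$.}
We differentiate the transport equations $j\le s$ times and multiply by
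$\beta_\tau^j$. For $u=g,w_1,w_2$ two kinds of terms are harmless. Those in which
at least two derivatives fall on $\bar E$ gain a factor $\beta_\tau\le r$. Those of
the form $\beta_\tau^j\nabla^le\,\nabla^{j-l+1}u$ with $l\ge1$ have $L^p$ norm
$\la\beta^{-1}\nu^{-1}[e][u]$ by (\ref{sob}). Here $[e]\la\epsilon/\nu$, and outside
$S'$ we can use $\epsilon\nu^{49}$ instead. By Lemma~\ref{crossing} both kinds
contribute $\tO(\nu^{36})\sup[u]$.

For $g$ there remains the derivative of the vector field $(V,W,F)$. For
$2\le\tau\le T-1$ its symmetric part has norm at most
\[
\max\{\tfrac12,\tfrac12|1+(hh_Y)_Y|\}+O(\eta)\le1+O(\eta)
\]
on $\supp g$, by Lemmas~\ref{facts}\,(b) and \ref{graph}\,(c). The resulting growth
of the Euclidean norm $|\nabla^jg|$ is compensated by the decay of $\beta_\tau^j$.
The remaining times have bounded length. By (\ref{datasmall}),
$\mathcal G\la\epsilon+\nu^{36}\mathcal G$, that is, $\mathcal G\la\epsilon$.

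\smallskip\noindent{\em The norm of $w_j$.}
The equation is
\[
(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)w_j=-e\cdot\nabla_v\bar f_j,\qquad w_j(t_0)=0.
\]
Source terms with at least two derivatives on $\bar f_j$ gain a factor $r$. In the
remaining ones $E[g]$ contributes $\tO(\nu^{50})\mathcal G$, by
Lemmas~\ref{thinfield} and \ref{crossing} for $S'$. By the same lemmas for $S$, the
field $E[w]$ contributes at most $C\|\nabla\bar f_j\|_\infty\mathcal D$, where
\[
\mathcal D=|I|\,\mathcal W_1+(\kappa T)^{1/2}\mathcal W_2 .
\]
The terms with one derivative on $(v,\bar E)$ contribute at most
$C(|I|\sqrt T+\kappa^{1/4}T^{1/2})\mathcal W_j=o(1)\mathcal W_j$. Altogether
\[
\mathcal W_j\le C\|\nabla\bar f_j\|_\infty\mathcal D+\mathcal E,\qquad
\mathcal E\la\nu^{50}\mathcal G+\nu^{36}\mathcal W .
\]
By (S1) and (S5) this implies $\mathcal D\le o(1)\mathcal D+\mathcal E$. Hence
$\mathcal W\la\mathcal E$, and therefore $\mathcal W\la\epsilon\nu^{50}$.

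\smallskip
All assumptions are improved, so they hold up to $\sup I'$, and the solution
exists up to that time. The stated bounds follow from (\ref{sob}) and
Lemma~\ref{thinfield}. Finally, $u=w+g$ solves
$\partial_tu=-v\cdot\nabla_xu-E\cdot\nabla_vu-e\cdot\nabla_v\bar f$. Induction on $i$
gives $\beta^{i+j}\|\partial_t^i\nabla^ju\|_p\la\epsilon$ for $i+j\le s$, and hence the
last claim.
\end{proof}

\begin{lem}\label{back}
The solution $f$ exists on $[0,t_0]$, and assertions (a)--(c) of
Proposition~\ref{step} hold. Outside $S'$,
\begin{equation}\label{offstrip}
|\nabla E|+\|\nabla f(t,x,\cdot)\|_2\le A:=Ce^{\sqrt T}.
\end{equation}
\end{lem}
\begin{proof}
On $[0,t_0]$ let $u=f-\bar f$ and
$[u]=\sum_{j\le m}e^{-j\sqrt T}\|\nabla^ju\|_2$. In the energy estimate for $u$, the
linear terms of top order are controlled by (S4), because
\[
\|\nabla^jE[u]\cdot\nabla_v\bar f\|_2\le
C\|\nabla^ju\|_2\sup_x\|\nabla\bar f(t,x,\cdot)\|_2 .
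\]
The other linear terms gain a factor $e^{-\sqrt T}$, which absorbs the higher
derivatives of $\bar f$. Hence
\[
\bigl|\tfrac{d}{dt}[u]\bigr|\le C\sqrt T\,[u]+e^{C\sqrt T}[u]^2 .
\]
With (\ref{datasmall}) this gives existence on $[0,t_0]$ and (a). Assertion (b) and
(\ref{offstrip}) follow from (a) and Lemmas~\ref{thin} and \ref{window}. Inside $S'$
the left hand side of (\ref{offstrip}) is at most $\nu^{-14}$.

We already know that $L_6'\le CT$. For $j\ge7$ we differentiate (\ref{vlasov}) $j$
times. The terms $\nabla^lE\,\nabla^{j-l+1}f$ with $2\le l<j$ have $L^2$ norm at most
$C_j\|f\|_{H^{j-1}}^2$. To the other terms we apply Lemma~\ref{crossing} with $p=2$.
On a time interval $J$ they contribute at most
\[
C_j\bigl(A|J|+(\kappa'T|J|)^{1/2}\nu^{-14}\bigr)\sup_J\|f\|_{H^j},
\]
which can be absorbed if $|J|$ is a small multiple of $1/A$, depending on $j$.
Iterating forward and backward from $t_0$ we get
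\[
\sup_t\|f\|_{H^j}\le e^{C_jA}\Bigl(\|f(t_0)\|_{H^j}+\sup_t\|f\|_{H^{j-1}}^2\Bigr).
\]
Since $\|g_0\|_{H^j}\le e^{C_jT}$, induction on $j$ proves (c).
\end{proof}

\section{Proof of Proposition~\ref{step}}\label{secstep}
It remains to check that the solutions $f$ form a stage. Let
\[
\ell_1'=\beta\ell_1(\Gamma+1)/\varsigma,\qquad\ell_2'=\beta\ell_2,
\]
and let $\tau'=(\tau-\tau_2)/\nu$, $X'$, $Y'$ be the variables (\ref{scaled}) for
the new data. Then (S1) holds; in particular $\omega'\le T^{-2}$. The bounds in
(S3) deteriorate by $O(1/T)$, which is less than $T^{-1/2}-T'^{-1/2}$. At time
$t_0'$ all particles satisfy $v_1\ge\dot x_1^{\ast\prime}+1/(2T)$. Hence (S3)
holds, and (S4) follows from (\ref{offstrip}). For (S5) we take $f_1'=\bar f+w$ and
$f_2'=g$. Their supports are disjoint at time $t_0$ by (S3), and so they remain
disjoint. The rest of (S5) follows from Lemmas~\ref{thin} and \ref{window}. We now
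prove (S2). Let $t\in I'$ and $L=\nu^{-1/4}$.

\smallskip\noindent{\em The density near the target.}
Let $|x-x^{\ast\prime}(t)|\le L\beta$. We label $(t,x,v)$ by the orbit of $\bar E$
through this point, and we compare $g$ with
\[
g^0=\epsilon\sum_i\epsilon_i\,\chi\Bigl(\frac{P_2-P_2^i}{\alpha}\Bigr)\,
n_i\bigl(\tau',\,Y'-iX'+(\theta/\alpha)^M\bigr),
\]
where the $i$-th term is defined for orbits near $z_i$. Particles of $g$ with
$|y|\ge c$ stay at a fixed positive scaled distance from the target, since in the
model $Y(\tau_2)=y^M$. So only $|y|\le c$ matters. For these orbits
$|b|+|\tau-\tau_c|\la L\beta$.

Suppose that $g\neq0$ or $g^0\neq0$ at the point. In the first case
$|\xi|\la\beta$ by Lemma~\ref{shadow}, and we can use (\ref{lower}). In both cases
we get for some $i$ that
\begin{equation}\label{vset}
|P_2-P_2^i|\le2\alpha,\qquad|\theta|\la\alpha L^{1/M},\qquad
|P_1-P_1^i|+|\tilde V-i|\la\nu .
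\end{equation}
During the time $|\tau-\tau_c|$ the motion relative to the target is uniform up to
an error $\tO(L^2\beta^2)$. Therefore
\[
b=Y-Y^\ast-\frac{\tilde W}{\Gamma+\tilde V}(X-X^\ast)+\tO(L^2\beta^2)
=\beta\bigl(Y'-iX'+\tO(\nu L)\bigr).
\]
With (\ref{taylor}) this gives
\[
(b-B)/\beta=Y'-iX'+(\theta/\alpha)^M+\tO(\nu L).
\]
In particular $|\xi|\la\beta$ in the second case too. So (\ref{inte}) and
Lemma~\ref{shadow}\,(b) apply to the orbit of $E$ through the point. The functions
$\Lambda$ and $\partial(b-B)/\partial\xi$ differ from their values at $z_i$ by
$\tO(\nu)$. By the choice of $d_i$ and by (\ref{tauc}), the initial values of this
orbit satisfy $\chi(Y(0))=1$, $P_2(0)=P_2+\tO(r)$, and
\[
\frac{d_iW(0)}{r}=\frac{b-B}{\beta}+\tO(\nu),\qquad
\frac{c_i(P_1(0)-P_1^i)}{\nu}=\tau'+\tO(\nu).
\]
Inserting this into (\ref{data}) we find $|g-g^0|\la\epsilon\nu L$.

We integrate over the set (\ref{vset}), using $(P_2,\theta)$ as variables. The
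Jacobian $|\partial v/\partial(P_2,\theta)|$ equals $J_i(1+\tO(\nu))$, where
$J_i=\lambda^2\ell_1\ell_2(1+o(1))$ is its value on $z_i$ at time $\tau_2$. The
result is
\begin{equation}\label{dens}
|\rho_g-\rho^0|\la\epsilon\alpha^2\nu^{1/2}\qquad\mbox{for }
|x-x^{\ast\prime}|\le L\beta,
\end{equation}
where, for all $x$,
\[
\rho^0=\epsilon\alpha^2\|\chi\|_1\sum_i\epsilon_iJ_i
\int n_i(\tau',Y'-iX'+\theta^M)\,d\theta .
\]
The $i$-th term of $\rho^0$ is constant along lines with normal $(-i\omega',1)$. We
integrate the kernel in (\ref{field}) along these lines and choose $\epsilon_i$ by
\[
\epsilon_iJ_i\|\chi\|_1=\lambda^2\ell_2(1+i\omega'^2)^{1/2}.
\]
Since $\epsilon\alpha^2=\beta\nu^{-2}$, the field of $\rho^0$ is
\begin{equation}\label{ideal}
E^0=\lambda'^2\ell_2'\sum_i(-i\omega',1)\,(\mathcal K_Mn_i)(\tau',Y'-iX').
\end{equation}

\smallskip\noindent{\em The field near the target.}
For $d\ge\beta$, the mass of $\rho^0$ within distance $d$ of the target is
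$\la\epsilon\alpha\beta d^{1+1/M}$. The same bound holds for the particles of $g$
with $|y|\le c$. Indeed, $g\la\epsilon$, and these particles satisfy
$|P_2-P_2^i|\le2\alpha$ and $|b-B|\la\beta$. Within distance $d$ they have
$|\tau_c-\tau|+|b|\la d$, and so $|\theta|\la d^{1/M}$ by (\ref{lower}). The
functions $\tau_c,P_2,\theta,b-B$ are coordinates in which the volume element is
$\la1$. The particles with $|y|\ge c$ have total mass $\la\epsilon r$.

Now let $|x-x^{\ast\prime}|\le L\beta/2$, and split the integral which defines the
field of $\rho_g-\rho^0$ at $x$. The disk of radius $\beta^2$ about $x$ contributes
$\tO(\beta^2\nu^{-13})$, by the gradient bound in Lemma~\ref{window}. The rest of
the disk in (\ref{dens}) contributes $\tO(\epsilon\alpha^2\nu^{1/2})$. By a dyadic
summation the exterior contributes
$\tO(\epsilon\alpha^2L^{-1+1/M}+\epsilon r)$. Since $|E[w]|\la\beta\nu^{37}$,
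\[
|e-E^0|\la\beta\nu^{-2}\,\nu^{1/5}.
\]
On the other hand, Lemma~\ref{window} gives
\[
\beta^j|\nabla_{t,x}^j(e-E^0)|\la\beta\nu^{-2}\,\nu^{-11},\qquad j<s .
\]
We interpolate between these bounds on cubes of side $\beta$ in $(t,x)$. As
$N'+2\le(s-1)/200$, we obtain for $|x-x^{\ast\prime}|\le L\beta/4$ that
\begin{equation}\label{close}
\beta^j|\nabla_{t,x}^j(e-E^0)|\la\beta\nu^{-2}\,\nu^{1/10},\qquad j\le N'+2 .
\end{equation}

The new scaled force is obtained by dividing the components of
\[
E^0+(e-E^0)+\bigl(\bar E(t,x)-\bar E(t,x^{\ast\prime}(t))\bigr)
\]
by $\lambda'^2\ell_j'$, which is $\beta\nu^{-2}$ up to factors $\tO(1)$. The region
in (S2) lies within distance $\tO(\beta)$ of the target. A derivative with respect
to $\Gamma'\tau'$, $X'$, or $Y'$ is a physical derivative multiplied by
$\tO(\beta)$. So the third term contributes $\tO(\nu^2)$, and by (\ref{close}) the
second contributes $\tO(\nu^{1/10})$. By (\ref{ideal}) and Lemma~\ref{facts}\,(d),
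the first term gives the force required in (S2) up to $O(T'R^{-1/2})$. The sum of
these errors is less than $\eta'=\exp(-T^{5/6})$. This proves (S2) and
Proposition~\ref{step}. \qed

\section{Proof of Theorem~\ref{main}}\label{secproof}
\setcounter{equation}{0}
The system is invariant under $f\mapsto\mu f(t,\mu x,\mu v)$. We may therefore
assume that $|E[f_\ast]|\le1/4$, and that $|x|,|v|\le1/4$ on $\supp f_\ast$. We fix
$m\ge6$ with $4M(1-\vartheta)>13$ and write $s(m)=10^7m$.

\smallskip\noindent{\em The first stage.}
We prepare the first beam by an auxiliary force, which is switched off before time
zero. Let $\bar f$ be the solution with $\bar f(0)=f_\ast$, and for large $T$ let
\[
\lambda=e^{\sqrt T/4},\quad\ell_1=\lambda^{-2},\quad\ell_2=\ell_1/T,\quad
\kappa=T^{-4},\quad t_0=-\tau_2/\lambda .
\]
Let $x^\ast$ be the orbit of $\bar E=E[\bar f]$ with position $0$ and velocity
$(-1/2,0)$ at time $t_0$. On the window $I$, conditions (S1) and (S3)--(S5) hold
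with $f_1=\bar f$ and $f_2=0$. The scaled version of $\bar E$ and its derivatives
are $O(T^C\lambda^{-2})$. We let the model force from (S2) act, in addition to the
self-consistent field, on the particles of $g$ only. The force $F$ which they feel
in the absence of $e$ then satisfies (S2).

Section~\ref{secflow}, Lemmas~\ref{shadow} and \ref{window}, and
Section~\ref{secstep} use (S2) only for the motion of these particles and of the
target. They apply unchanged, with $m'=m$ and $s=s(m)+6$, and they yield
(\ref{offstrip}) on $I'$. The auxiliary force vanishes for $\tau\ge\tau_1$. So on
$I'$, which starts at $t_0'=0$, we obtain true solutions, and they form a stage of
order $m$ and length $T'$. By Lemma~\ref{window},
$L'_{s(m)+5}\le CT\le\sqrt{T'}$, and
\[
\|f(0)-f_\ast\|_{C^{0,\vartheta}}\la\beta^{1-\vartheta}\nu^{-13}.
\]
This norm and $|I'|$ tend to zero as $T\to\infty$.

\smallskip\noindent{\em The iteration.}
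We apply Proposition~\ref{step} repeatedly with $m'=m$ and $s=s(m)$. By (c) the
hypothesis $L_{s+5}\le\sqrt T$ is reproduced once $T$ is large. The same inequality
shows that $L_j/\sqrt T\to0$ along the iteration, for every fixed $j$. Thus after
finitely many steps we can pass to order $m+1$ and continue with that order, and so
on. We obtain stages with lengths $T_n\to\infty$, orders $m_n\to\infty$, nested
windows, and starting times $t_{0,n}$ which increase to some $t^\ast<\delta$. Let
$\bar f_n$ be the member selected from the $n$-th stage.

By (a), the sequence $(\bar f_n)$ converges in every $H^j$, uniformly on compact
subsets of $[0,t^\ast[$. The limit $f$ is a solution. By (S3) its field is bounded
by one and its support is uniformly bounded. If the first stage is long enough,
then $f_0=f(0)$ satisfies $\|f_0-f_\ast\|_{C^{0,\vartheta}}<\delta$.

\smallskip\noindent{\em Blow-up.}
Let $t_n=t_{0,n}+2/\lambda_n$, so that $t_n<t_{0,n+1}$ and $t_n\to t^\ast$. Since
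$\Phi_Y(2,0)=1$, condition (S2) gives
\[
\|\nabla E[\bar f_n](t_n)\|_\infty\ge\lambda_n^2/2\ge T_n^6/2 .
\]
The standard logarithmic estimate for singular integrals,
\[
\|\nabla E[u]\|_\infty\le C(1+\|\nabla\rho_u\|_\infty)\log(2+\|u\|_{H^6}),
\]
holds for functions with support in a fixed ball. It shows that
$\|\nabla\rho_{\bar f_n}(t_n)\|_\infty\ge T_n^5$ for large $n$. By (b), these two
norms change by at most one when we pass to $\bar f_{n+1}$. By (a), all later steps
together change them by a bounded amount. Hence $\|\nabla E(t_n)\|_\infty$ and
$\|\nabla\rho_f(t_n)\|_\infty$ tend to infinity, and the solution cannot be
continued to $t^\ast$. \qed

\section{Appendix: Facts on the model field}
We prove the four parts of Lemma~\ref{facts}.

\smallskip\noindent{\em The lower bound (a).}
Only the times at which $U=h$ matter. The function $h$ has one sign on each half
line and increases near zero, so $h_Y\ge-C|h|^{1/2}$. With $\delta=T^{-2}$ we get
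along the curve
\[
\frac{d}{d\tau}\,\frac12\log(h^2+\delta^2)
=h_Y-\frac{\delta^2h_Y}{h^2+\delta^2}+O(T^{-3}/\delta)\le h_Y+\frac CT .
\]
The logarithm varies by at most $C\log T$, and (a) follows.

\smallskip\noindent{\em The rates (b).}
With $z=Y^2$,
\[
h_Y=(1-z)(1-5z),\qquad(hh_Y)_Y=(1-z)^2(1-22z+45z^2).
\]
The bound on $h_Y$ is clear. The last factor on the right is at least $-2$. For
$z\le1/3$ it is at most $1$. For $1/3\le z\le1$ it is at most $z(45z-19)$, and we
use $z(1-z)\le1/4$ and $(1-z)(45z-19)<4$. Near $z=1$ the product is small.

\smallskip\noindent{\em The controls (c).}
Adding a small multiple of $\phi(\tau,Y-X)$ to the force changes the graph $W=U$ to
first order by the solution $d$ of
\[
d_\tau+Vd_X+Ud_Y+U_Yd=\phi(\tau,Y-X),\qquad d(T-1)=0 .
\]
There is no source after time $T$. The first variation of $B^a$ therefore arises
from $d(T)$ by a change of variables and multiplication by a function without
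zeros. So it suffices to realize arbitrary $N$-jets of $d(T)$ at the two points
$(X,V,Y)=(-2i,i,0)$, $i=0,1$.

On the orbit through the $i$-th point, $Y-X=i(\tau_2-\tau)$. For $T-1<\tau<T$ these
two values are at distance at least two. Let
$\phi(\tau,y)=\psi(\tau)(y-i(\tau_2-\tau))^j$ near one of them and $\phi=0$ near the
other, where $\psi\in C_c^\infty(]T-1,T[)$. Then $d(T)$ vanishes near the other
point. Since $h_Y(0)=1$, its Taylor series at the $i$-th point starts with
\[
\int\psi(\tau)\,e^{\tau-T}
\bigl(e^{\tau-T}Y-(X+2i)-(\tau-T)(V-i)\bigr)^j\,d\tau .
\]
The functions $\tau^ne^{l\tau}$ are linearly independent, so every homogeneous
polynomial of degree $j$ is obtained for a suitable $\psi$. By induction on $j$ all
pairs of jets are realized. We choose the $\phi_j$ such that their jets form a
basis. Up to a time shift nothing here depends on $T$.

\smallskip\noindent{\em The profiles (d).}
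The inner integral in $\mathcal K_\mu n$ is the convolution of $n$ with
$|y|^{1/\mu-1}/\mu$. Hence $\mathcal K_\mu$ is the convolution with a nonzero
multiple of $\operatorname{sgn}(y)|y|^{1/\mu-1}$. Its inverse has as symbol a
multiple of $\operatorname{sgn}(\zeta)|\zeta|^{1/\mu}$. Thus
$\mathcal K_\mu^{-1}\Phi$ is smooth and, with all its derivatives, is
$O((1+|y|)^{-1-1/\mu})$. Let $\psi\ge0$ be a cut-off function with support in
$[1/2,T+2]$ which equals one on $[1,T+1]$. With the even cut-off function $\chi$ of
Section~\ref{secpert} we put
\[
n_0(\tau,y)=\chi(y/R)\bigl(\mathcal K_\mu^{-1}\Phi(\tau,y)+C\psi(\tau)\bigr),
\]
where $C$ is so large that $n_0\ge0$. For $|y|\le5T$, cutting off the first term
causes an error $O(1/R)$. The second term produces
$C\psi(\tau)R^{1/\mu}(\mathcal K_\mu\chi)(y/R)$. This is $O(TR^{1/\mu-1})$, because
$\mathcal K_\mu\chi$ is smooth and odd. Derivatives obey the same bounds, and
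$1/\mu-1\le-1/2$. The function $n_1$ is defined in the same way from $\phi^a$. \qed

\end{document}
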